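\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}[section]
\newtheorem{nrem}{Notational Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tp}{^{\intercal}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\trG}{\operatorname{tr}_{\Gamma}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
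\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\Van}{Van}

\title{Edge universality for polynomials in Ginibre matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a non-commutative polynomial $P$ of arbitrary degree in independent complex Ginibre matrices, assuming only that $P$ is not composite. We prove that at all but finitely many points on the boundary of the limiting spectrum (i) the density of the Brown measure has a jump of explicit height, and (ii) the local eigenvalue statistics converge to those at the edge of the Ginibre ensemble, on the scale set by this height. Both statements are derived from results on linear pencils, which also apply to Gaussian Kronecker matrices and to deformed Gaussian matrices with a block variance profile.
\end{abstract}

\maketitle

\section{Introduction}

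Let $X=(X_1,\dots,X_d)$ be independent $N\times N$ complex Ginibre matrices, so that all entries are i.i.d.\ $\mathcal N_{\C}(0,1/N)$, and let $P$ be a polynomial in $d$ non-commuting variables. It was shown recently \cite{Han1,CKMYZ} that the eigenvalue distribution of $P(X)$ converges as $N\to\infty$ to the Brown measure
\begin{equation}\label{eq:Brown}
\mu_P=\frac{1}{4\pi}\Delta_z\,\tau\big(\log|P(c)-z|^2\big),
\end{equation}
where $c=(c_1,\dots,c_d)$ is a free circular family in a von Neumann algebra with trace $\tau$.

This paper is about the individual eigenvalues of $P(X)$ near the boundary of $\spec P(c)$. For $P=x_1$ the picture is classical \cite{FH,BS}. The limiting density drops from $1/\pi$ to $0$ on the unit circle, and in the coordinate $z=1+\zeta/\sqrt N$ the correlation functions converge to those of the determinantal process with kernel
\begin{equation}\label{eq:K}
K(\zeta,\zeta')=\frac{1}{2\pi}\,e^{\zeta\overline{\zeta'}-|\zeta|^2/2-|\zeta'|^2/2}\erfc\Big(\frac{\zeta+\overline{\zeta'}}{\sqrt2}\Big).
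\end{equation}
The \emph{edge universality} problem asks whether the same process appears for a general polynomial.

We give a positive answer. Call $P$ \emph{composite} if $P=q(Q)$ for a non-commutative polynomial $Q$ and a univariate polynomial $q$ of degree at least two. If $P$ is non-constant and not composite, then the following hold at all but finitely many points $z_0\in\partial\spec P(c)$.
\begin{itemize}
\item[(a)] (Sharp edge) Near $z_0$ the boundary is an analytic curve, across which the density of $\mu_P$ jumps from an explicit value $\rho_0>0$ to zero.
\item[(b)] (Universality) Let $\mathbf n\in\C$ be the outer unit normal at $z_0$. In the coordinate
\[
z=z_0+\frac{\mathbf n\,\zeta}{\sqrt{\pi N\rho_0}},
\]
all correlation functions of the eigenvalues of $P(X)$ converge locally uniformly to $\det[K(\zeta_a,\zeta_b)]$.
\end{itemize}
Neither the hypothesis on $P$ nor the finite exceptional set can be removed; see Examples \ref{ex:corner} and \ref{ex:square}.

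We prove (a) and (b) for linear pencils with holomorphic matrix coefficients, in Theorems \ref{thm:dens} and \ref{thm:univ}, and reduce polynomials to pencils in Theorem \ref{thm:poly}. The results on pencils have a second application. Alt and Kr\"uger \cite[Section 1]{AK} expect the Ginibre edge statistics to persist for deformed matrices with a variance profile. Theorem \ref{thm:univ} confirms this for complex Gaussian entries when the profile and the deformation are constant on finitely many blocks of equal size.

\subsection{Previous works}
On the macroscopic scale, convergence to \eqref{eq:Brown} was proved for quadratic $P$ by Cook, Guionnet and Husson \cite{CGH}, and in any degree by Han \cite{Han1}; see \cite{Han2} for non-Gaussian entries and adjoints. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} treated all polynomials in GUE matrices. They also showed that the support of $\mu_P$ equals $\spec P(c)$, and that $\mu_P$ is absolutely continuous in our setting. The spectrum itself was studied by Miyagawa \cite{Miy}, and the location of the eigenvalues of Kronecker matrices in \cite{AEKN}.

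The closest work to Theorem \ref{thm:dens} is that of Erd\H{o}s and Ji \cite{EJ}. They proved that the Brown measure of $a+c_1$, with $a$ free from $c_1$, has under a mild assumption either a jump or quadratic decay at each boundary point. Alt and Kr\"uger \cite{AK} refined this and extended it to circular elements over a commutative algebra. Linearizations of polynomials have a non-commutative and typically very degenerate covariance, and are not covered by these results.

On the microscopic scale, edge universality is known for i.i.d.\ matrices \cite{CES} and for their additive deformations \cite{LZ1,CCEJ}; see \cite{LZ2,CEJ} for the statistics at critical points. Among genuinely non-linear polynomials we are aware of local results only for products and closely related models \cite{AB,LW}. These rest on an exact determinantal structure, which is not known even for $X_1X_2+X_2X_1$.

\subsection{Methods}
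We start from the main idea of \cite{EJ}. The spectrum is a superlevel set $\{f\ge1\}$ of a strictly subharmonic function, and near the edge the unstable Dyson equation of the Hermitization reduces to one cubic equation, governed by $f-1$ and by a positive coefficient $\kappa$. In our setting $f$ is the Perron eigenvalue of a completely positive map, and the cubic equation is the component of a matrix Dyson equation along the Perron eigenvector. This leads to (a).

For (b) we carry out the same reduction at finite $N$. For a single Gaussian matrix one would split off $k$ eigenvalues by a partial Schur decomposition and then use a duality formula for characteristic polynomials, as in \cite{LZ1,LZ2,MO}. Since $X_1,\dots,X_d$ have no common invariant subspace, we use the Kac--Rice formula instead. It expresses the $k$-point function by two integrals of fixed dimension. The first runs over Gram matrices of eigenvectors, and its exponent is a relative entropy. The second comes from duality, and its exponent is quartic in the Perron direction, with the cubic equation as its critical point equation. At the edge both integrals can be controlled globally without deforming contours. The non-Perron directions contribute the same determinant to each of them, and the Kac--Rice Jacobian cancels both factors. Only $\partial f$ and $\kappa$ remain, and they fix the scale.

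\subsection{Organization}
Section \ref{sec:result} contains the model and the results, and Section \ref{sec:ex} gives examples. After the preliminaries in Section \ref{sec:prelim}, we prove Theorems \ref{thm:dens} and \ref{thm:univ} in Sections \ref{sec:dens} and \ref{sec:univ}. Theorem \ref{thm:poly} is proved in Appendix \ref{app:poly}.

\begin{nrem}
We write $M_n=\C^{n\times n}$, $\langle A,A'\rangle=\Tr A^*A'$ and $\|A\|^2=\langle A,A\rangle$, with the unnormalized trace. Lebesgue measures on spaces of matrices are those induced by this norm. Scalars are identified with multiples of the identity. We write $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$ and $\Van(z)=\prod_{a<b}(z_a-z_b)$.
\end{nrem}

\begin{nrem}
Constants $C,c_0>0$ may change from line to line. They depend on the pencil, the edge point, the order $k$ of the correlation function and a bound on the rescaled variables, but never on $N$.
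\end{nrem}

\section{Definitions and main results}\label{sec:result}

\begin{defn}\label{def:pencil}
A \emph{pencil} is a tuple $B=(B_1,\dots,B_d)$ of holomorphic functions from an open set $\Omega\subset\C$ to $M_n$. We put
\[
D_N(z)=\det\Big(I-\sum_jB_j(z)\otimes X_j\Big),\qquad \cL(z)=I-\sum_jB_j(z)\otimes c_j,
\]
\[
\cU(z)=(\Tr\otimes\tau)\log|\cL(z)|^2,\qquad \mu=\frac1{4\pi}\Delta\,\cU .
\]
We denote by $f(z)$ the spectral radius of the positive map
\[
\Phi_z(Y)=\sum_jB_j(z)YB_j(z)^*,\qquad Y\in M_n.
\]
We call $B(z)$ \emph{irreducible} if the non-empty products of $B_1(z),\dots,B_d(z)$ span $M_n$.
\end{defn}

Irreducibility is an open condition. When it holds, the Perron--Frobenius theorem for positive maps \cite{EH} states that $f(z)>0$ is a simple eigenvalue of $\Phi_z$, with positive definite left and right eigenvectors $\Gamma_l,\Gamma_r$. In particular $f$ is real analytic near $z$, and so is
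\begin{equation}\label{eq:kappa}
\kappa(z)=\frac{\Tr(\Gamma_l\Gamma_r\Gamma_l\Gamma_r)}{(\Tr\Gamma_l\Gamma_r)^2}>0 .
\end{equation}

\begin{defn}
A point $z_0\in\Omega$ is an \emph{edge point} if $B(z_0)$ is irreducible and $f(z_0)=1$. It is \emph{sharp} if $\alpha:=\partial f(z_0)\neq0$, and \emph{critical} otherwise.
\end{defn}

\subsection{Results}
The first theorem describes the macroscopic density.

\begin{thm}\label{thm:dens}
Let $z_0$ be an edge point and $\kappa=\kappa(z_0)$. In a neighborhood of $z_0$ we have
\begin{equation}\label{eq:pot}
\cU=(f-1)_+^2\,H,\qquad H\text{ real analytic},\qquad H(z_0)=\frac1{2\kappa}.
\end{equation}
Thus $\mu$ has a density $\rho$ there, which vanishes on $\{f\le1\}$ and behaves as follows when $z\to z_0$ in $\{f>1\}$.
\begin{itemize}
\item[(i)] {\rm(Sharp edge)} If $z_0$ is sharp, then
\[
\rho(z)=\rho_0+O(|z-z_0|),\qquad \rho_0:=\frac{|\alpha|^2}{\pi\kappa}.
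\]
\item[(ii)] {\rm(Quadratic edge)} If $z_0$ is critical, then
\[
\rho(z)=\frac{|\partial f(z)|^2+(f(z)-1)\,\partial\bar\partial f(z_0)}{\pi\kappa}+O(|z-z_0|^3).
\]
Here $\partial\bar\partial f(z_0)>0$, unless $D_N'(z_0)=0$ for all $N$ and all values of the matrices $X_j$.
\end{itemize}
\end{thm}

Our main result concerns the zeros of $D_N$. Let $p_k^{(N)}$ be their $k$-point correlation function, that is, the intensity of ordered $k$-tuples of distinct zeros.

\begin{thm}\label{thm:univ}
Let $z_0$ be a sharp edge point, $\kappa=\kappa(z_0)$, and
\begin{equation}\label{eq:eps}
\epsilon=-\frac1\alpha\sqrt{\frac\kappa N}.
\end{equation}
For large $N$ the zeros of $D_N$ near $z_0$ are almost surely simple, and for every $k\ge1$
\begin{equation}\label{eq:univ}
\lim_{N\to\infty}|\epsilon|^{2k}\,p_k^{(N)}(z_0+\epsilon\zeta_1,\dots,z_0+\epsilon\zeta_k)=\det\big[K(\zeta_a,\zeta_b)\big]_{a,b=1}^k ,
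\end{equation}
uniformly over distinct $\zeta_1,\dots,\zeta_k$ in any bounded set. In particular, the rescaled zeros converge in distribution to the determinantal process with kernel $K$.
\end{thm}

The outer normal of $\{f\ge1\}$ at $z_0$ is $\mathbf n=-\bar\alpha/|\alpha|$, so that $\epsilon=\mathbf n/\sqrt{\pi N\rho_0}$. Statements (a) and (b) therefore follow from these two theorems and the next one. Subtracting a constant, we may assume $P(0)=0$.

\begin{thm}\label{thm:poly}
Let $P$ be a non-constant polynomial with $P(0)=0$. There is an explicit pencil on $\C\setminus\{0\}$ such that
\[
D_N(z)=\det\big(I-z^{-1}P(X)\big),\qquad \mu=\mu_P|_{\C\setminus\{0\}},\qquad \spec P(c)\setminus\{0\}=\{f\ge1\},
\]
and $\partial\bar\partial f>0$ at each of its critical edge points. If $P$ is not composite, then all but finitely many points of $\partial\spec P(c)$ are sharp edge points.
\end{thm}

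\begin{rem}[Kronecker matrices]
Let $A_0,\dots,A_d\in M_n$. Away from $\spec A_0$, the eigenvalues of $A_0\otimes I+\sum_jA_j\otimes X_j$ are the zeros of $D_N$ for $B_j(z)=(z-A_0)^{-1}A_j$. Taking $A_0=\diag(a_i)$ and coefficients $\sigma_{il}E_{il}$, with matrix units $E_{il}$, gives a deformed Gaussian matrix with block variance profile $(\sigma_{il}^2)$. Then $B(z)$ is irreducible whenever the profile is, and $f(z)$ is the Perron eigenvalue of $(\sigma_{il}^2|z-a_i|^{-2})_{i,l}$.
\end{rem}

\begin{rem}[Scope]
The proof of Theorem \ref{thm:univ} uses that the entries are complex Gaussian and that no adjoints $X_j^*$ occur. We make no claim about local statistics in the bulk or at the exceptional points.
\end{rem}

\section{Examples}\label{sec:ex}

The pencils below come from the construction in Appendix \ref{app:poly}.

\begin{ex}
For the anticommutator $P=x_1x_2+x_2x_1$ one has $n=3$, $f(z)=\sqrt2/|z|$ and $\kappa=3/8$. Every point of the circle $|z|=\sqrt2$ is sharp, with $\rho_0=1/(3\pi)$. Hence \eqref{eq:univ} holds with $\epsilon=z_0\sqrt{3/(2N)}$.
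\end{ex}

\begin{ex}\label{ex:corner}
For $P=x_1+x_2+x_1x_2$ one has
\[
B_1(z)=\begin{pmatrix}1/z&1/z\\0&0\end{pmatrix},\qquad B_2(z)=\begin{pmatrix}1/z&0\\1&0\end{pmatrix},\qquad f(z)=\frac{1+|1+z|}{|z|^2}.
\]
All points of the curve $|z|^2=1+|1+z|$ are sharp except $z=-1$. There $P-z=(1+x_1)(1+x_2)$ factorizes, and the boundary has a corner.
\end{ex}

\begin{ex}\label{ex:square}
For the composite polynomial $P=x_1^2$, the eigenvalues near $1$ are the squares of the eigenvalues of $X_1$ near $1$ and near $-1$. These two groups are asymptotically independent by the explicit Ginibre kernel. The limiting two-point function therefore does not vanish on the diagonal, and (b) fails.
\end{ex}

\section{Preliminaries}\label{sec:prelim}

\subsection{Balanced form}
A similarity $B_j\mapsto SB_jS^{-1}$ changes none of $D_N$, $\cU$, $f$ and $\kappa$. Let $B(z)$ be irreducible, and let $S$ be the positive definite solution of $S^2\Gamma_rS^2=\Gamma_l$. After this similarity the two Perron eigenvectors coincide, so that
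\begin{equation}\label{eq:bal}
\Phi_z(\Gamma)=\Phi_z^*(\Gamma)=f(z)\Gamma,\qquad\Gamma>0,\qquad \Tr\Gamma^2=1,\qquad\kappa(z)=\Tr\Gamma^4 .
\end{equation}
We then say that $B(z)$ is \emph{balanced}. The matrix $S$ can be chosen real analytic in $z$.

Put $\Psi=\Phi_z/f(z)$. The positive map $\Psi^*\Psi$ fixes $\Gamma>0$, so its powers are bounded. Hence $\Psi$ is a contraction for $\|\cdot\|$. The space $\Gamma^\perp$ is invariant under $\Psi$ and $\Psi^*$. For a contraction, $\re\langle Y,(I-\Psi)Y\rangle=0$ forces $\Psi Y=Y$. Since the eigenvalue $1$ is simple, we obtain
\begin{equation}\label{eq:gap}
\re\langle Y,(I-\Psi)Y\rangle\ge c_0\|Y\|^2,\qquad Y\in\Gamma^\perp .
\end{equation}

Suppose that an edge point $z_0$ is balanced. We omit the argument $z_0$ and write $\Phi'(Y)=\sum_jB_j'YB_j^*$. Then
\begin{equation}\label{eq:alpha}
\alpha=\langle\Gamma,\Phi'(\Gamma)\rangle,\qquad \fd:=\det\big((I-\Phi)|_{\Gamma^\perp}\big)>0.
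\end{equation}
The first identity is first order perturbation theory. The second follows from \eqref{eq:gap}, because $\Phi$ preserves Hermitian matrices.

\subsection{Dyson equation}
Fix any $z\in\Omega$ and write $\Phi=\Phi_z$ in this subsection. For $\eta>0$ define the positive definite matrices
\[
V=\eta\,(\mathrm{id}\otimes\tau)(\cL\cL^*+\eta^2)^{-1},\qquad W=\eta\,(\mathrm{id}\otimes\tau)(\cL^*\cL+\eta^2)^{-1}.
\]
They satisfy $\Tr V=\Tr W$. The Hermitization of $\cL$ is a shifted matrix-valued semicircular element. The diagonal blocks of its Dyson equation \cite[Chapters 9--10]{MS} read
\begin{equation}\label{eq:Dyson}
V=(\wt W+\wt V^{-1})^{-1},\qquad W=(\wt V+\wt W^{-1})^{-1},\qquad \wt V:=\eta+\Phi^*(V),\quad\wt W:=\eta+\Phi(W).
\end{equation}
We also need the identity
\begin{equation}\label{eq:FK}
(\Tr\otimes\tau)\log(\cL\cL^*+\eta^2)=\log\det(I+\wt W\wt V)-\Tr V\Phi(W);
\end{equation}
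see \cite{Kar,CKMYZ} for formulas of this type. To verify it, note that by \eqref{eq:Dyson} the right side is stationary in $V$ and $W$. Thus both sides have $\eta$-derivative $\Tr V+\Tr W$, and both equal $2n\log\eta+o(1)$ as $\eta\to\infty$. The left side tends to $\cU(z)$ as $\eta\to0$.

\section{Proof of Theorem \ref{thm:dens}}\label{sec:dens}

We first balance $B(z)$ at every $z$ near $z_0$, so that $\Gamma$ and $\Psi$ are real analytic in $z$. The next lemma plays the role of \cite[Lemma 5.1]{EJ}.

\begin{lem}\label{lem:cubic}
Let $s_0>0$ be small, and let $z$ be sufficiently close to $z_0$. Let $(V,W)$ be a limit point of the solutions of \eqref{eq:Dyson} as $\eta\to0$; such limit points exist. Put $s=\Tr V$, $v=\langle\Gamma,V\rangle$ and $w=\langle\Gamma,W\rangle$. Then $s\le s_0$,
\[
V=v\Gamma+O(s^3),\qquad W=w\Gamma+O(s^3),
\]
and $s>0$ if and only if $f(z)>1$.
\end{lem}

\begin{proof}
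By rescaling the $B_j$, consider \eqref{eq:Dyson} for $\Phi=\varphi\Psi$ with $\varphi\in[0,f(z)]$. Define $s,v,w$ also for $\eta>0$. Since $V,W,\Gamma$ are positive and $\Tr V=\Tr W$, the numbers $s,v,w,\|V\|,\|W\|$ are comparable. For small $s$ and $\eta$ we have
\[
V=\wt V-\wt V\wt W\wt V+O((s+\eta)^5),
\]
and similarly for $W$. By \eqref{eq:gap}, the maps $I-\varphi\Psi$ and $I-\varphi\Psi^*$ are uniformly invertible on $\Gamma^\perp$. Projecting onto $\Gamma^\perp$ gives $V=v\Gamma+O(\eta+s^3)$ and $W=w\Gamma+O(\eta+s^3)$. Projecting onto $\Gamma$ then gives the cubic equation
\begin{equation}\label{eq:cubic}
(1-\varphi)v+\kappa(z)\varphi^3v^2w=O(\eta+s^5).
\end{equation}

Assume $\eta\le s_0^4$ and $f(z)\le1+s_0^3$. If $s=s_0$, then the left side of \eqref{eq:cubic} is at least $c_0s_0^3$ and the right side is $O(s_0^4)$, which is impossible. Since $s$ is continuous in $\varphi$, and $s\le n\eta$ at $\varphi=0$, we get $s<s_0$ at $\varphi=f(z)$.

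Now let $\eta\to0$. If $f(z)\le1$, then \eqref{eq:cubic} gives $s^3\le Cs^5$, so $s=0$. If $f(z)>1$, we use the bound $V\ge\wt V/(1+\|\wt V\|\|\wt W\|)$ from \eqref{eq:Dyson}. Pairing it with $\Gamma$ gives $\|\wt V\|\|\wt W\|\ge f(z)-1$ for all $\eta>0$. Hence $s>0$ in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dens}]
If $f(z)\le1$, then $\cU(z)=0$ by Lemma \ref{lem:cubic} and \eqref{eq:FK}. Let $\varphi=f(z)>1$, and for a limit point put $\wh V=V/v$, $\wh W=W/w$ and $\sigma=vw$. Then $\wh V,\wh W\in\Gamma+\Gamma^\perp$ are Hermitian and
\begin{equation}\label{eq:hat}
\wh V=\varphi\Psi^*(\wh V)\big(I+\sigma\varphi^2\Psi(\wh W)\Psi^*(\wh V)\big)^{-1},\qquad
\wh W=\varphi\Psi(\wh W)\big(I+\sigma\varphi^2\Psi^*(\wh V)\Psi(\wh W)\big)^{-1}.
\end{equation}
Keep the first equation and the $\Gamma^\perp$-component of the second, and regard $z$ and $\varphi$ as independent parameters. For $\varphi=1$ the triple $(\wh V,\wh W,\sigma)=(\Gamma,\Gamma,0)$ is a solution. The linearization there is triangular, with diagonal blocks $(I-\Psi^*)|_{\Gamma^\perp}$, $(I-\Psi)|_{\Gamma^\perp}$ and $\kappa(z)$. By the implicit function theorem there is a locally unique solution, real analytic in $(z,\varphi)$, and
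\[
\wh V-\Gamma=O(|\varphi-1|),\qquad\wh W-\Gamma=O(|\varphi-1|),\qquad\sigma=\frac{\varphi-1}{\kappa(z)}+O(|\varphi-1|^2).
\]
For small $s_0$, Lemma \ref{lem:cubic} shows that every limit point is given by this solution. The limit of \eqref{eq:FK} is thus the value at $\varphi=f(z)$ of the real analytic function
\begin{align*}
\log\det\big(I+\sigma\varphi^2\Psi(\wh W)\Psi^*(\wh V)\big)-\sigma\varphi\Tr\wh V\Psi(\wh W)
&=\sigma(\varphi^2-\varphi)-\frac{\kappa(z)}2\sigma^2+O(|\varphi-1|^3)\\
&=\frac{(\varphi-1)^2}{2\kappa(z)}+O(|\varphi-1|^3).
\end{align*}
This proves \eqref{eq:pot}. In particular $\cU$ is $C^{1,1}$, so $\mu$ has a density. On $\{f>1\}$ it is given by
\[
\pi\rho=2H|\partial f|^2+2H(f-1)\partial\bar\partial f+4(f-1)\re(\partial f\,\bar\partial H)+(f-1)^2\partial\bar\partial H .
\]
The expansions in (i) and (ii) follow.

It remains to determine the sign of $\partial\bar\partial f(z_0)$ when $\alpha=0$. We return to the holomorphic pencil, balanced at $z_0$ only. By \eqref{eq:alpha} we have $\Phi'(\Gamma)\in\Gamma^\perp$, so there is $A\in M_n$ with $(I-\Phi)(A\Gamma)=\Phi'(\Gamma)$. Replace $B_j(z)$ by $e^{-(z-z_0)A}B_j(z)e^{(z-z_0)A}$. This preserves $f$ and $D_N$, and the new pencil satisfies $\Phi'(\Gamma)=0$. Hence the right Perron eigenvector, normalized by $\langle\Gamma,\Gamma_r\rangle=1$, has vanishing first derivatives at $z_0$. Differentiating the eigenvalue equation twice gives
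\[
\partial\bar\partial f(z_0)=\sum_j\big\|\Gamma^{1/2}B_j'\Gamma^{1/2}\big\|^2 .
\]
If this is zero, then $B_j'=0$ for all $j$, and so $D_N'(z_0)=0$ identically.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec:univ}

Throughout this section $z_0$ is a sharp edge point, $B(z_0)$ is balanced, $k$ is fixed and $m=kn$. The points $z_1,\dots,z_k$ lie in a small disk around $z_0$, which may depend on $k$. We identify $M_m=M_k\otimes M_n$, extend $\Phi$ to $\mathrm{id}\otimes\Phi$, and define
\[
\trG(q\otimes Y)=\langle\Gamma,Y\rangle\,q,\qquad G_0=I_k\otimes\Gamma,\qquad\cY=\{Y=Y^*\in M_m:\trG Y=0\}.
\]
Each Hermitian $G$ is the orthogonal sum of $(\trG G)\otimes\Gamma$ and an element of $\cY$. The map $I-\Phi$ acts on $\cY$ with determinant $\fd^{k^2}$.

\subsection{Matrix arguments}
Let $T\in M_k$ have eigenvalues $z_1,\dots,z_k$. For a holomorphic $M_n$-valued function $y$ put
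\[
y(T)=\sum_{r\ge0}(T-z_0)^r\otimes\frac{y^{(r)}(z_0)}{r!}.
\]
The map $y\mapsto y(T)$ is multiplicative. By the Cayley--Hamilton theorem it depends only on the remainder of $y$ modulo $\chi(z)=\prod_a(z-z_a)$. In particular $\|y(T)\|\le C_y(1+\|T\|)^{k-1}$. We define
\[
\Phi_T(G)=\sum_jB_j(T)GB_j(T)^* .
\]
For triangular $T$ the matrices $B_j(T)$ are block triangular with diagonal blocks $B_j(z_a)$. Their ranges thus span $\C^m$, and $\Phi_T(G)>0$ whenever $G>0$.

\begin{lem}\label{lem:words}
There is a finite set of words in $B_1,\dots,B_d$ whose remainders form a basis of $M_n[z]/(\chi)$ for all $z_1,\dots,z_k$ near $z_0$. The matrices $T\otimes I_n$ and $I_k\otimes u$, with $u\in M_n$ unitary, are linear combinations of these words evaluated at $T$, with coefficients bounded by $C$.
\end{lem}

\begin{proof}
The unital algebra generated by the $B_j$ modulo $(z-z_0)^2$ maps onto $M_n$. The kernel of this map is a sub-bimodule of $(z-z_0)M_n$, so it is zero or all of $(z-z_0)M_n$.

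If the kernel is zero, the algebra is the graph of a derivation of $M_n$. All such derivations are inner, so $B_j'=AB_j-B_jA$ for some $A$. Then $\Phi'(\Gamma)=(I-\Phi)(A\Gamma)$ and $\alpha=0$, a contradiction.

Hence some polynomial in the $B_j$ equals $(z-z_0)I+O((z-z_0)^2)$. Multiplying its powers by words, we span $M_n[z]/((z-z_0)^k)$. Choose a basis of words. Remainders modulo $\chi$ depend continuously on $(z_a)$, so these words remain a basis near $z_0$, with a bounded change of basis. Apply this to $y(z)=zI$ and $y(z)=u$.
\end{proof}

\subsection{Kac--Rice formula}
Since $X_j\tp$ has the same law as $X_j$, we may take $D_N(z)=\det L(z)$, where
\[
L(z)U=U-\sum_jB_j(z)UX_j,\qquad U\in\C^{n\times N}.
\]
For an upper triangular $T$ with diagonal $(z_1,\dots,z_k)$ and for $G>0$, define
\begin{align}
\cI(T,G)&=\Tr\big(\Phi_T(G)^{-1}G\big)-\log\det\big(\Phi_T(G)^{-1}G\big)-m\ \ge0,\label{eq:I}\\
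J(T,G)&=\E\Big[\prod_a|D_N'(z_a)|^2\ \Big|\ U=\sum_jB_j(T)UX_j\Big].\label{eq:J}
\end{align}
Here $U\in\C^{m\times N}$ is any matrix with $UU^*=G$; by unitary invariance its choice does not matter. In numerical analysis such a $(U,T)$ is called an invariant pair \cite{Kr}. For us it replaces the Schur form. We write $T^\circ$ for the strictly upper triangular part of $T$.

\begin{prop}\label{prop:KR}
Let $N>k+m^2$. The zeros of $D_N$ near $z_0$ are almost surely simple, and
\begin{equation}\label{eq:KR}
p_k^{(N)}(z_1,\dots,z_k)=\frac{2^{k(k-1)/2}C_N}{\pi^k|\Van(z)|^2}\int e^{-N\cI(T,G)}J(T,G)\,\frac{\dd T^\circ\,\dd Y}{(\det G)^m}.
\end{equation}
The integral is over all $T^\circ$ and all $Y\in\cY$ with $G=G_0+Y>0$, and $C_N=(1+o(1))(N/2\pi)^{m^2/2}$.
\end{prop}

\begin{proof}
Let $Z=\diag(z_a)$ have distinct entries. Stack non-zero vectors $U_a\in\ker L(z_a)$ into $U\in\C^{m\times N}$, so that
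\begin{equation}\label{eq:U}
U=\sum_jB_j(Z)UX_j .
\end{equation}

We first show that almost surely every such $U$ has rank $m$. Suppose its column space $E$ has dimension $r<m$. By \eqref{eq:U}, the space $E^+=\sum_jB_j(Z)E$ contains $E$. If $E^+=E$, then $E$ is invariant under the algebra generated by the $B_j(Z)$, which is $M_n^{\oplus k}$ by Lemma \ref{lem:words}. As all $U_a$ are non-zero, this would give $E=\C^m$. Hence $\dim E^+\ge r+1$, and \eqref{eq:U} imposes at least $(r+1)N$ independent affine conditions on $X$. The pairs $(Z,U)$ with $U$ of rank $r$ form a complex manifold of dimension at most $k+r(N+m)<(r+1)N$. The corresponding $X$ thus lie in the projection of an analytic set of dimension less than $dN^2$, which is a null set.

Next we apply the Kac--Rice formula \cite[Theorem 6.2 and Proposition 6.5]{AW}. It states that a $C^2$ Gaussian field between spaces of equal dimension, with non-degenerate one-point distributions, almost surely has only non-degenerate zeros. Their intensity is the density of the field at $0$ times the conditional expectation of the absolute Jacobian. We use it for the field $(L(z_a)U_a)_a$ on the set where $U$ has rank $m$, in affine charts where one coordinate of each $U_a$ equals $1$.

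At a zero, the complex Jacobian of $(z,U_a)\mapsto L(z)U_a$ is $\pm D_N'(z)$. This follows by differentiating $\det L(z)$ in a basis consisting of $U_a$ and the remaining coordinate vectors. The case $k=1$ thus shows that the zeros of $D_N$ are simple, and $k$-tuples of them correspond bijectively to zeros of the field.

With $G=UU^*$, the columns of the right side of \eqref{eq:U} are independent $\mathcal N_\C(0,\Phi_Z(G)/N)$ vectors. The density of the field at $0$ is therefore
\[
\mathsf p(U)=(N/\pi)^{mN}\det\Phi_Z(G)^{-N}\exp\big(-N\Tr\Phi_Z(G)^{-1}G\big).
\]
The measure $\mathsf p(U)J(Z,G)\,\dd U$ is invariant under $U_a\mapsto t_aU_a$ for $t_a\in\C\setminus\{0\}$. Hence
\begin{equation}\label{eq:KR0}
p_k^{(N)}=\pi^{-k}\int\mathsf p(U)J(Z,G)\prod_a\delta(\log s_a(U))\,\dd U
\end{equation}
for any functions $s_a$, positive almost everywhere, that transform as $s_a\mapsto|t_a|^2s_a$. Indeed, this is the chart formula when $s_a$ is the squared modulus of a coordinate of $U_a$, and by invariance the integral does not depend on the choice. We define $s_a$ by $\trG G=h\diag(s_a)h^*$, with $h$ upper triangular with unit diagonal.

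The image of $\dd U$ under $U\mapsto G$ is a multiple of $(\det G)^{N-m}\dd G$. Comparing with the Wishart law, the image of $\mathsf p(U)\,\dd U$ is $C_Ne^{-N\cI(Z,G)}(\det G)^{-m}\dd G$, where
\[
C_N^{-1}=\int_{G>0}e^{-N(\Tr G-\log\det G-m)}\frac{\dd G}{(\det G)^m}=(1+o(1))\Big(\frac{2\pi}N\Big)^{m^2/2}.
\]
Write $G=(h\otimes I)(\diag(s_a)\otimes\Gamma+Y)(h\otimes I)^*$ with $Y\in\cY$. At $s_1=\dots=s_k=1$ we have
\[
\dd G=2^{k(k-1)/2}\prod_a\dd s_a\prod_{a<b}\dd^2h_{ab}\,\dd Y .
\]
Put $T=h^{-1}Zh$. Conjugation by $h\otimes I$ shows that $\cI$, $J$ and $\det G$ take the same values at $(Z,G)$ and at $(T,G_0+Y)$. Finally, $T_{ab}-(z_a-z_b)h_{ab}$ depends only on entries of $h$ closer to the diagonal. So $h\mapsto T^\circ$ is a bijection with Jacobian $|\Van(z)|^2$, and \eqref{eq:KR0} becomes \eqref{eq:KR}.
\end{proof}

\subsection{The exponent}
The next lemma confines the integral \eqref{eq:KR} to a neighborhood of one point.

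\begin{lem}\label{lem:action}
On the domain of \eqref{eq:KR}, also when some $z_a$ coincide, $\cI=\cI(T,G)$ satisfies
\begin{gather}
\|T\|+\|G\|+\|G^{-1}\|+\|\Phi_T(G)^{-1}\|\le Ce^{C\cI},\label{eq:apriori}\\
\cI\ge c_0\min\big\{1,\|T^\circ\|^2+\|Y\|^2\big\}-C\max_a|z_a-z_0|^2.\label{eq:coercive}
\end{gather}
\end{lem}

\begin{proof}
From $\trG G=I$ and $\Gamma>0$ we get $\|G\|\le C$ and $(\mathrm{id}\otimes\Tr)G\ge c_0$. Each eigenvalue $\lambda$ of $\Phi_T(G)^{-1}G$ satisfies $\lambda-1-\log\lambda\le\cI$, so that
\[
(2\cI+2)^{-1}G\le\Phi_T(G)\le e^{\cI+1}G .
\]
The upper bound shows that $G^{-1/2}B_j(T)G^{1/2}$ has operator norm at most $e^{(\cI+1)/2}$. By Lemma \ref{lem:words},
\[
\|G^{-1/2}(T\otimes I)G^{1/2}\|+\|G^{-1/2}(I\otimes u)G^{1/2}\|\le Ce^{C\cI}
\]
for all unitary $u\in M_n$. Thus $(I\otimes u)G(I\otimes u)^*\le Ce^{C\cI}G$. Averaging over $u$ gives $c_0\le Ce^{C\cI}G$. This bounds $G^{-1}$, and then also $T$ and $\Phi_T(G)^{-1}$, which proves \eqref{eq:apriori}.

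We next show that if all $z_a$ equal $z_0$, then $\cI$ vanishes only at $(T,G)=(z_0,G_0)$. If $\cI=0$, then $\Phi_T(G)=G>0$, so the powers of $\Phi_T$ are bounded. Suppose $T^\circ\neq0$. Choose $e\in\C^k$ with $e':=T^\circ e\ne0$ and $T^\circ e'=0$. For $A\in M_n$,
\[
\Phi_T(ee'^*\otimes A)=ee'^*\otimes\Phi(A)+e'e'^*\otimes\Phi'(A),\qquad\Phi_T(e'e'^*\otimes A)=e'e'^*\otimes\Phi(A).
\]
Hence $\trG\Phi_T^r(ee'^*\otimes\Gamma)=ee'^*+r\alpha\,e'e'^*$, which is unbounded in $r$. This contradiction shows $T=z_0$. Then $(I-\Phi)Y=0$, so $Y=0$.

By \eqref{eq:apriori}, the set $\{\cI\le1\}$ is compact when the $z_a$ range over a small closed disk. It therefore suffices to prove \eqref{eq:coercive} near $(z_0,G_0)$. There, with $\dot T=T-z_0$,
\begin{align}
\cI&=\tfrac12\Tr\big(G^{-1}(G-\Phi_T(G))\big)^2+O(\|G-\Phi_T(G)\|^3),\label{eq:hess}\\
G-\Phi_T(G)&=(I-\Phi)Y-\dot T\otimes\Phi'(\Gamma)-\big(\dot T\otimes\Phi'(\Gamma)\big)^*+O(\|\dot T\|^2+\|\dot T\|\|Y\|).\label{eq:lin}
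\end{align}
Applying $\trG$ to the linear part of \eqref{eq:lin} gives $-\alpha\dot T-\bar\alpha\dot T^*$, which determines $T^\circ$. Since $I-\Phi$ is invertible on $\cY$, the linear part is injective in $(T^\circ,Y)$. This proves \eqref{eq:coercive}.
\end{proof}

\subsection{Characteristic polynomials}
From now on $z_a=z_0+\epsilon\zeta_a$ with bounded $\zeta_a$. Let $\wh L_a$ be defined like $L(z_a)$, but with matrices of size $N-m$ whose entries still have variance $1/N$. Put
\[
\cZ_\eta=\E\prod_a\det\big(\wh L_a^*\wh L_a+\eta^2\big),
\]
\[
F_k(\zeta)=\int_{M_k}\exp\Big(-\sum_{a,b}(\zeta_a+\bar\zeta_b)|q_{ab}|^2-\frac12\Tr(qq^*)^2\Big)\dd q .
\]

\begin{lem}\label{lem:char}
Uniformly over bounded $\zeta$,
\[
\cZ_0=\Big(\frac N\kappa\Big)^{k^2/2}(\pi\fd)^{-k^2}\big(F_k(\zeta)+o(1)\big),\qquad\cZ_{N^{-3/4}}\le CN^{k^2/2}.
\]
\end{lem}

\begin{proof}
Let $Z=\diag(z_a)$. We claim that
\begin{equation}\label{eq:dual}
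\cZ_\eta=\Big(\frac N\pi\Big)^{m^2}\int_{M_m}e^{-N\|Q\|^2}\det\big(I+(\eta+\Phi_Z(Q))(\eta+Q^*)\big)^{N-m}\dd Q .
\end{equation}
This is a version of the standard duality for characteristic polynomials; compare \cite{Gr}. Let $\mathbf L=\bigoplus_a\wh L_a$. Write $\det(\mathbf L^*\mathbf L+\eta^2)$ as the Berezin integral of
\[
\exp\big(\eta\bar\psi\psi+\eta\bar\xi\xi+\bar\psi\mathbf L\xi-\bar\xi\mathbf L^*\psi\big)
\]
over Grassmann vectors $\psi_p,\xi_p$ of length $m$, where $1\le p\le N-m$. The expectation of the random part is
\[
\exp\Big(-\frac1N\sum_{p,p'}\bar\psi_p\,\Phi_Z(\xi_{p'}\bar\xi_{p'})\,\psi_p\Big)=\E_Q\exp\Big(\sum_p\bar\psi_p\Phi_Z(Q)\psi_p+\sum_p\bar\xi_pQ^*\xi_p\Big),
\]
where $Q\in M_m$ has i.i.d.\ $\mathcal N_\C(0,1/N)$ entries. The Berezin integral now factorizes over $p$, which gives \eqref{eq:dual}.

Let $0\le\eta\le N^{-3/4}$ and fix a small $r>0$. The Cauchy--Binet formula and the Cauchy--Schwarz inequality give
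\[
2\log|\det(I+AA')|\le\log\det(I+AA^*)+\log\det(I+A'^*A')\le\|A\|^2+\log\det(I+A'^*A').
\]
The norm of $\Phi_Z$ tends to $1$, and $\|Q\|^2-\log\det(I+QQ^*)\ge c_r\|Q\|^2$ for $\|Q\|\ge r$, with some $c_r>0$. So the region $\|Q\|\ge r$ contributes $O(e^{-c_0N})$ to \eqref{eq:dual}.

For $\|Q\|\le r$ write $Q=q\otimes\Gamma+Q^\perp$ with $\trG Q^\perp=0$. Then
\begin{multline*}
\|Q\|^2-\log\det\big(I+(\eta+\Phi_Z(Q))(\eta+Q^*)\big)=\langle Q^\perp,(I-\Phi)Q^\perp\rangle-\langle Q,(\Phi_Z-\Phi)Q\rangle+\frac\kappa2\Tr(qq^*)^2\\
+O\big(\|Q^\perp\|\|Q\|^3+N^{-1/2}\|Q\|^4+\|Q\|^6+\eta\|Q\|+\eta^2\big).
\end{multline*}
By \eqref{eq:gap} and $\Phi_Z-\Phi=O(N^{-1/2})$, the real part is at least $c_0(\|Q^\perp\|^2+\|q\|^4)-C/N$. Moreover, by \eqref{eq:alpha} and \eqref{eq:eps},
\[
\langle q\otimes\Gamma,(\Phi_Z-\Phi)(q\otimes\Gamma)\rangle=-\sqrt{\frac\kappa N}\sum_{a,b}(\zeta_a+\bar\zeta_b)|q_{ab}|^2+O(\|q\|^2/N).
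\]
Rescale $q$ by $(\kappa N)^{-1/4}$ and $Q^\perp$ by $N^{-1/2}$. The lower bound on the real part gives $\cZ_\eta\le CN^{k^2/2}$ and justifies dominated convergence. For $\eta=0$, the limiting integral over $Q^\perp$ equals $\pi^{m^2-k^2}\fd^{-k^2}$, and the one over $q$ equals $F_k(\zeta)$.
\end{proof}

\subsection{The Jacobian}
We now compare $J$ with $\cZ_0$.

\begin{lem}\label{lem:J}
There is a continuous function $M(T,G)$, independent of $N$, such that $0\le M\le Ce^{C\cI}$, $M(z_0,G_0)=|\alpha\fd|^{2k^2}$, and
\begin{equation}\label{eq:Jest}
\big||\Van(z)|^{-4}J(T,G)-M(T,G)\cZ_0\big|\le Ce^{C\cI}N^{-1/4}\cZ_{N^{-3/4}} .
\end{equation}
\end{lem}

\begin{proof}
Take $U=(G^{1/2},0)$, and split $X_j$ into blocks $X_j^{11},X_j^{12},X_j^{21},X_j^{22}$ according to $N=m+(N-m)$. The condition in \eqref{eq:J} reads
\[
\sum_jB_j(T)G^{1/2}X_j^{11}=G^{1/2},\qquad\sum_jB_j(T)G^{1/2}X_j^{12}=0 .
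\]
Under this condition the four families of blocks remain independent. The families $X^{21}$ and $X^{22}$ are unaffected. The family $X^{12}$ is centered, and
\begin{equation}\label{eq:mean}
\E X_j^{11}=G^{1/2}B_j(T)^*\Phi_T(G)^{-1}G^{1/2}.
\end{equation}
The fluctuations of $X^{11}$ and $X^{12}$ are circular Gaussian with covariance operator at most $1/N$, since they are orthogonal projections of the unconditioned ones.

\emph{Step 1: removing the known zeros.} Let $B_j[w,z]=(B_j(w)-B_j(z))/(w-z)$. Define linear maps from $\C^k$ to $\C^{n\times N}$ by
\[
\iota e=(e\tp\otimes I_n)U,\qquad\Lambda(w)e=-(e\tp\otimes I_n)\sum_jB_j[w,T]\,UX_j .
\]
The condition in \eqref{eq:J} gives $L(w)\iota=\Lambda(w)(w-T)\tp$. Let $\iota^+=(\iota^*\iota)^{-1}\iota^*$ and
\[
\wt L(w)=\Lambda(w)\iota^++L(w)(I-\iota\iota^+).
\]
Then $L(w)=\wt L(w)\big(\iota(w-T)\tp\iota^++I-\iota\iota^+\big)$, so $D_N(w)=\det(w-T)\det\wt L(w)$. Therefore
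\begin{equation}\label{eq:Van}
\prod_a|D_N'(z_a)|^2=|\Van(z)|^4\prod_a|\det\wt L(z_a)|^2 .
\end{equation}
With respect to $\C^{n\times N}=\C^{n\times m}\oplus\C^{n\times(N-m)}$ we have
\[
\wt L(z_a)=\begin{pmatrix}\mathsf M_a+\mathsf E_a&\mathsf R_a\\ \mathsf C_a&\wh L_a\end{pmatrix}.
\]
Here $\mathsf M_a$ is deterministic of size $nm$, and $\wh L_a$ is built from $X^{22}$. The entries of $\mathsf E_a$, the columns of $\mathsf C_a$ and the rows of $\mathsf R_a$ are complex linear functions of $X^{11}-\E X^{11}$, $X^{12}$ and $X^{21}$, respectively. By \eqref{eq:apriori}, these linear maps and $\mathsf M_a$ have norms at most $Ce^{C\cI}$. We set $M=\prod_a|\det\mathsf M_a|^2$.

\emph{Step 2: the value at $(z_0,G_0)$.} At this point \eqref{eq:mean} equals $I_k\otimes\Gamma^{1/2}B_j^*\Gamma^{-1/2}$. Split $\C^{n\times m}$ into $k$ copies of $M_n$, and conjugate each by right multiplication with $\Gamma^{1/2}$. Then $\mathsf M_a$ becomes the direct sum of $k$ copies of
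\[
A\mapsto(I-\Phi)A-\ell(A)\,\Phi'(\Gamma),
\]
where $\ell$ is a linear functional with $\ell(\Gamma)=1$. The adjugate of $I-\Phi$ is $\fd\,\Gamma\langle\Gamma,\cdot\rangle$, so this map has determinant $-\alpha\fd$. Thus $M(z_0,G_0)=|\alpha\fd|^{2k^2}$.

\emph{Step 3: the error.} Condition on $X^{22}$. Almost surely $S=\wh L_a^{-1}$ exists, and
\[
\det\wt L(z_a)=(\det\mathsf M_a+\theta_a)\det\wh L_a,\qquad\theta_a:=\det(\mathsf M_a+\mathsf E_a-\mathsf R_aS\,\mathsf C_a)-\det\mathsf M_a .
\]
A $p\times p$ minor of $\mathsf R_aS\,\mathsf C_a$ has the form $p!\,\langle\mathbf r,\Pi S^{\otimes p}\mathbf c\rangle$. Here $\Pi$ is the projection onto antisymmetric tensors, $\mathbf r$ is a tensor product of $p$ conjugated rows of $\mathsf R_a$, and $\mathbf c$ is a tensor product of $p$ columns of $\mathsf C_a$. By Wick's formula, $\E\,\mathbf r\mathbf r^*$ and $\E\,\mathbf c\mathbf c^*$ have operator norm at most $Ce^{C\cI}N^{-p}$. Since $\mathbf r$ and $\mathbf c$ are independent, the second moment of the minor is at most
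\[
Ce^{C\cI}N^{-2p}\|\Pi S^{\otimes p}\|^2=Ce^{C\cI}N^{-2p}e_p(SS^*),
\]
where $e_p$ is the $p$-th elementary symmetric function of the eigenvalues. Expanding $\theta_a$ in minors gives
\[
\E\big[|\theta_a|^2\,\big|\,X^{22}\big]\le Ce^{C\cI}\Big(\frac1N+\sum_{p=1}^{nm}N^{-2p}e_p(SS^*)\Big)\le Ce^{C\cI}N^{-1/2}\omega_a^2,
\]
where $\omega_a^2:=\det(I+N^{-3/2}SS^*)\ge1$. Given $X^{22}$, the variable $\theta_a$ is a polynomial of bounded degree in Gaussian variables. By hypercontractivity its conditional $L^{2k}$ norm is at most $Ce^{C\cI}N^{-1/4}\omega_a$. H\"older's inequality then yields
\[
\Big|\E\Big[\prod_a|\det\mathsf M_a+\theta_a|^2\,\Big|\,X^{22}\Big]-M\Big|\le Ce^{C\cI}N^{-1/4}\prod_a\omega_a^2 .
\]
Multiply by $\prod_a|\det\wh L_a|^2$ and take the expectation. Since $|\det\wh L_a|^2\omega_a^2=\det(\wh L_a^*\wh L_a+N^{-3/2})$, this and \eqref{eq:Van} give \eqref{eq:Jest}.
\end{proof}

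\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:univ}]
To obtain uniformity, we let $\zeta$ vary with $N$ along a convergent sequence. By Lemmas \ref{lem:char} and \ref{lem:J}, the quantity $N^{-k^2/2}|\Van(z)|^{-4}J\,(\det G)^{-m}$ is at most $Ce^{C\cI}$.

Outside any fixed neighborhood of $(z_0,G_0)$ we have $\cI\ge c_0$ for large $N$, by \eqref{eq:coercive}. There \eqref{eq:apriori} gives
\[
e^{-(N-C)\cI}\le Ce^{-c_0N/2}(1+\|T\|)^{-k^2}.
\]
The right side is integrable in $T^\circ$, and $Y$ is bounded. So this region makes an exponentially small contribution to \eqref{eq:KR}.

Inside the neighborhood, put $T=z_0+\epsilon\Theta$ and $G=G_0+N^{-1/2}Y$, where $\Theta$ is upper triangular with diagonal $\zeta$. By \eqref{eq:coercive}, the rescaled integrand is dominated by a Gaussian function of $(\Theta^\circ,Y)$. By \eqref{eq:hess} and \eqref{eq:lin},
\[
N\cI\to\tfrac12\Tr(G_0^{-1}\Xi)^2,\qquad\Xi=(I-\Phi)Y+\frac{\sqrt\kappa}\alpha\,\Theta\otimes\Phi'(\Gamma)+\Big(\frac{\sqrt\kappa}\alpha\,\Theta\otimes\Phi'(\Gamma)\Big)^* .
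\]
As $Y$ runs over $\cY$, the matrix $\Xi$ runs over the affine space $\trG\Xi=\sqrt\kappa(\Theta+\Theta^*)$, with Jacobian $\fd^{k^2}$.

Let $\mathsf H$ be a GUE matrix of size $m$, with density proportional to $e^{-\Tr\mathsf H^2/2}$. Then $G_0^{1/2}\mathsf HG_0^{1/2}$ has density $(2\pi)^{-m^2/2}(\det G_0)^{-m}e^{-\Tr(G_0^{-1}\Xi)^2/2}$. Its image under $\trG$ is a GUE matrix of size $k$ multiplied by $\|\Gamma^2\|=\sqrt\kappa$. Hence
\[
\int_\cY\frac{e^{-\Tr(G_0^{-1}\Xi)^2/2}}{(2\pi)^{m^2/2}(\det G_0)^m}\,\dd Y=\fd^{-k^2}(2\pi\kappa)^{-k^2/2}e^{-\Tr(\Theta+\Theta^*)^2/2}.
\]
Since $\frac12\Tr(\Theta+\Theta^*)^2=2\sum_a(\re\zeta_a)^2+\|\Theta^\circ\|^2$, integrating over $\Theta^\circ$ gives
\[
2^{k(k-1)/2}C_N\int e^{-N\cI}\frac{\dd T^\circ\dd Y}{(\det G)^m}=(1+o(1))\,\frac{|\epsilon|^{k(k-1)}}{(2\pi)^{k/2}\,\fd^{k^2}}\Big(\frac N\kappa\Big)^{k^2/2}e^{-2\sum_a(\re\zeta_a)^2}.
\]
For fixed $(\Theta^\circ,Y)$, Lemmas \ref{lem:char} and \ref{lem:J} give
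\[
\frac{J}{|\Van(z)|^2}=|\epsilon|^{k(k-1)}|\Van(\zeta)|^2\,|\alpha\fd|^{2k^2}\Big(\frac N\kappa\Big)^{k^2/2}(\pi\fd)^{-k^2}\big(F_k(\zeta)+o(1)\big).
\]
Insert these into \eqref{eq:KR} and use dominated convergence. The powers of $\fd$ cancel, and $|\epsilon\alpha|^2N/\kappa=1$. We obtain
\begin{equation}\label{eq:limit}
|\epsilon|^{2k}p_k^{(N)}(z_1,\dots,z_k)\longrightarrow\frac{|\Van(\zeta)|^2}{\pi^{k^2+k}(2\pi)^{k/2}}\,e^{-2\sum_a(\re\zeta_a)^2}F_k(\zeta).
\end{equation}

The right side does not depend on the pencil. To identify it, take $n=d=1$, $B_1(z)=1/z$ and $z_0=1$. Then $\alpha=-1$, $\kappa=1$, $\epsilon=N^{-1/2}$, and the zeros of $D_N$ are the eigenvalues of a Ginibre matrix. By \cite{FH,BS} the limit is $\det[K(\zeta_a,\zeta_b)]$. For instance, for $k=1$ the right side of \eqref{eq:limit} evaluates to $(2\pi)^{-1}\erfc(\sqrt2\re\zeta)$.

This proves \eqref{eq:univ}. Convergence in distribution follows from the convergence of factorial moments, since a determinantal process with a locally bounded Hermitian kernel is determined by its correlation functions.
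\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:poly}}\label{app:poly}

We use the following published results.
\begin{itemize}
\item[(A)] If $P$ is non-constant and not composite, then $P-z$ is irreducible in the free algebra for all but finitely many $z\in\C$ \cite{Vol}.
\item[(B)] If a non-commutative polynomial $F$ with $F(0)=1$ is irreducible, then $\det F(X)$ is an irreducible polynomial in the entries of $X$ for all large $N$ \cite[Theorem 4.3]{HKV}.
\item[(C)] A homogeneous polynomial $h$ of degree $r\ge1$ in $c_1,\dots,c_d$ satisfies $\|h\|_{\rm op}\le C\sqrt r\,\tau(h^*h)^{1/2}$ \cite{KS}.
\item[(D)] A non-zero non-commutative polynomial is invertible at some tuple of matrices. This is a consequence of Amitsur's theorem on generic matrices \cite[Section 3.2]{Row}.
\end{itemize}

\subsection{Linearization}
Every polynomial has a unique decomposition $h=h(0)+\sum_jx_j\,\partial_jh$. Let $\mathcal P$ be the span of all $\partial_{j_1}\cdots\partial_{j_r}P$ with $r\ge1$. It contains $1$, and its elements have degree less than $\deg P$. Let $\mathbf h$ be a column vector whose entries form a basis of $\mathcal P$ adapted to the filtration by degree. Define $S_j\in M_n$ and $b_j\in\C^n$ by $\partial_j\mathbf h=S_j\mathbf h$ and $\partial_jP=b_j\tp\mathbf h$. The $S_j$ are strictly triangular. We set
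\[
B_j(z)=S_j+z^{-1}\,\mathbf h(0)\,b_j\tp .
\]
With $b(x)\tp=\sum_jx_jb_j\tp$, we have $(I-\sum_jS_jx_j)\mathbf h=\mathbf h(0)$ and $b(x)\tp\mathbf h=P$. Hence
\[
I-\sum_jB_j(z)x_j=\Big(I-\sum_jS_jx_j\Big)\big(I-z^{-1}\mathbf h\,b(x)\tp\big).
\]
By the Schur complement identity, the direct sum of this matrix with $1$ differs from $I_n\oplus(1-P/z)$ only by unipotent triangular factors. This gives the formula for $D_N$. It also gives $\cU(z)=\tau\log|1-P(c)/z|^2$, so that $\mu=\mu_P$ on $\C\setminus\{0\}$. Moreover, $\cL(z)$ is invertible if and only if $z\notin\spec P(c)$.

\subsection{The spectrum}
The following description is in line with \cite{Miy}. Words in the $c_j$ are orthonormal, so $(I-\cL)^r$ has squared $L^2$ norm $\Tr\Phi_z^r(I)$. If $f(z)<1$, then (C) shows that the Neumann series for $\cL^{-1}$ converges in norm.

Conversely, let $\cL$ be invertible. Then $V/\eta\to V_0>0$ and $W=O(\eta)$ as $\eta\to0$. From \eqref{eq:Dyson} we get $V_0=I+\Phi_z^*(V_0)$, which implies $f(z)<1$. Thus $\spec P(c)\setminus\{0\}=\{f\ge1\}$.

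\subsection{Critical points}
Let $z_0\ne0$. By (D), choose matrices $X$ at which the top degree part of $P$ is invertible. As $t\to\infty$, the logarithmic derivative of $\det(I-z^{-1}P(tX))$ at $z_0$ equals
\[
\Tr(z_0-P(tX))^{-1}-\frac N{z_0}\longrightarrow-\frac N{z_0}\neq0 .
\]
So $D_N'(z_0)$ does not vanish identically. Theorem \ref{thm:dens} (ii) gives $\partial\bar\partial f>0$ at every critical edge point.

\subsection{Irreducibility}
We show that $B(z)$ is irreducible whenever $z\neq0$ and $P-z$ is irreducible. The matrices $B_j(z)\tp$ represent the operators
\[
\beta_jh=\partial_jh+z^{-1}h(0)\,\partial_jP,\qquad h\in\mathcal P .
\]
Since $h=h(0)(1-P/z)+\sum_jx_j\beta_jh$ and $\deg h<\deg P$, these operators have no common kernel. Their ranges span $\mathcal P$, because $\partial_jP=z\beta_j1$ and $\partial_jh=\beta_j(h-h(0))$.

By Burnside's theorem we can bring $B(z)$ to a block triangular form in which each diagonal block is irreducible or zero. By the previous paragraph, the first and last blocks are not zero. The polynomial $D_N(z)$ in the entries of $X$ is the product of the corresponding determinants of the blocks. For an irreducible block $\wh B$ with Perron eigenvalue $\wh f$, this determinant equals $1$ at $X=0$ and vanishes at $X_j=\wh f^{-1}\,\overline{\wh B_j}\oplus0$. So it is non-constant for $N\ge n$. By (B) there can be only one block.

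\subsection{Exceptional points}
Let $P$ be non-composite. By (A) and the previous step, $B(z)$ is irreducible outside a finite set $\mathcal E\ni0$. As $f$ is continuous, every point of $\partial\spec P(c)\setminus\mathcal E$ is an edge point.

The function $f$ is semi-algebraic, and so is the set of critical points in $\partial\spec P(c)\setminus\mathcal E$. If this set were infinite, it would contain an analytic arc. Along the arc we have $f=1$ and $\nabla f=0$, so the Hessian of $f$ annihilates the tangent direction. Its trace is positive, so it is positive in the normal direction. Then $f\ge1$ in a neighborhood of an inner point of the arc. That point would be interior to $\spec P(c)$, a contradiction. This completes the proof of Theorem \ref{thm:poly}.\qed

\end{document}
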